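\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage[left=2.5cm,right=2.2cm,top=2.5cm,bottom=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\title[A Non-Abelian Bloch--Ogus Theorem]{A Non-Abelian Bloch--Ogus Theorem over Regular Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\AffSp}{\mathbb{A}}
\newcommand{\ProjSp}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\et}{\text{\normalfont\'et}}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\HH}{H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

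\begin{document}

\begin{abstract}
We prove a non-abelian form of the Bloch--Ogus injectivity theorem for all regular local rings, ramified or not. For a prime $\ell$ invertible in the ring, the map from the absolute Galois group of the fraction field to the fundamental group splits over every finitely generated pro-$\ell$ subgroup. As a consequence, such a subgroup of the fundamental group of an arbitrary local ring is the absolute Galois group of a field.
\end{abstract}

\maketitle

\section{Introduction}

In this note we extend the injectivity part of the Bloch--Ogus theorem \cite{BO} to non-abelian coefficients and to all regular local rings. For a prime $\ell$, an \emph{$\ell'$-cover} is a connected finite \'etale cover of degree prime to $\ell$. A space is \emph{$\pi$-finite} if it has finitely many components and finitely many non-zero homotopy groups, all of them finite. We prove the following two theorems.

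\begin{theorem}\label{main}
Let $S$ be a regular local ring (possibly ramified of mixed characteristic) with fraction field $K$, and let $\ell$ be a prime invertible in $S$. Put $U=\spec S$ and $\eta=\spec K$. Let $\mathcal F$ be a locally constant sheaf of $\pi$-finite spaces on $U_{\et}$ whose homotopy groups $\pi_i$, $i\geqslant 1$, have orders invertible in $S$.
\begin{enumerate}
\item If $\mathcal F$ has a section over $\eta$, then it has a section over an $\ell'$-cover of $U$.
\item If two sections of $\mathcal F$ over $U$ are homotopic over $\eta$, then they are homotopic over an $\ell'$-cover of $U$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{galois}
Let $S$, $K$, $U$ and $\ell$ be as above, and let $\rho\colon \Gal(K)\to\pi_1(U)$ be the canonical surjection.
\begin{enumerate}
\item Let $\widetilde\Gamma\to\Gamma$ be any surjection of finite groups. If a $\Gamma$-torsor over $U$ lifts to a $\widetilde\Gamma$-torsor over $K$, then it lifts to a $\widetilde\Gamma$-torsor over an $\ell'$-cover of $U$.
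\item The map $\rho$ has a continuous homomorphic section over every topologically finitely generated closed pro-$\ell$ subgroup of $\pi_1(U)$.
\end{enumerate}
\end{theorem}

For Eilenberg--MacLane sheaves the covers can be removed by a trace argument, and we get the classical injectivity statement for every regular local ring.

\begin{corollary}\label{abelian}
Let $\Lambda$ be a locally constant sheaf of finite abelian groups on $U_{\et}$ of order invertible in $S$. Then $\HH^*_{\et}(U,\Lambda)\to\HH^*_{\et}(\eta,\Lambda)$ is injective.
\end{corollary}

Theorem~\ref{galois} also carries the Galois theory of fields over to local rings with arbitrary singularities, one prime at a time.

\begin{theorem}\label{transfer}
Let $A$ be any local ring, and let $\ell$ be a prime invertible in $A$.
\begin{enumerate}
\item Every topologically finitely generated closed pro-$\ell$ subgroup of $\pi_1(\spec A)$ is the absolute Galois group of a field of characteristic zero.
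\item If $a,b,c\in \HH^1_{\et}(A,\ZZ/\ell)$ and $a\cup b=b\cup c=0$, then the Massey product $\langle a,b,c\rangle$ contains zero.
\end{enumerate}
\end{theorem}

With abelian coefficients defined over the base, the exactness of the whole Cousin complex is known for regular local rings containing a field \cite{BO, CTHK, Pan}. Gaidai-Turlov \cite{GT} proved it for regular local rings geometrically regular over a discrete valuation ring, after work of Geisser \cite{Gei}, Schmidt and Strunk \cite{SS}, and L\"uders \cite{Lud}. Sakagaito \cite{Sak} treated henselian rings of dimension two. On ramified rings the Gersten injectivity can fail for algebraic $K$-theory \cite{Feld, OAI}. On the non-abelian side, Liu \cite{Liu} proved the unramified Grothendieck--Serre conjecture. The Colliot-Th\'el\`ene conjecture on quadratic forms was proved by Panin and Gaidai-Turlov \cite{PGT} in the unramified case, and by Tursunbaev \cite{Tur} for regular rings in which $2$ is invertible. Like \cite{Tur}, we reach ramified rings through Gabber's alterations and Popescu's approximation. For quadrics and $\ell=2$, our Theorem~\ref{index} follows from \cite{Tur} and Springer's theorem. We know of no earlier statement of Theorem~\ref{galois} for non-henselian rings and non-abelian kernels in this generality, even in dimension one.

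We do not treat the higher terms of the Cousin complex, and Gersten's conjecture for the $K$-theory of a discrete valuation ring remains open. We do not know whether the $\ell'$-covers in Theorems~\ref{main} and~\ref{galois} can be removed.

\section{Preliminaries}\label{preliminaries}

We fix a prime $\ell$ and a regular local ring $S$ with fraction field $K$. We write $U=\spec S$, and we denote by $u$ and $\eta$ the closed and the generic point of $U$. The corresponding fibers of a $U$-scheme $X$ are $X_u$ and $X_\eta$. A scheme of negative dimension is understood to be empty. Note that a finite \'etale cover of a connected scheme whose degree is prime to $\ell$ has a connected component that is an $\ell'$-cover.

The proof relies on the following known results.

\begin{enumerate}
\item \textit{Complete intersections}. Local complete intersection (l.c.i.) morphisms are stable under composition and flat base change, and the virtual relative dimension is additive. If $Z\to U$ is l.c.i.\ of virtual relative dimension $0$, then any closed embedding of $Z$ into a smooth $U$-scheme of relative dimension $c$ is regular of codimension $c$. The blow-up along a regular embedding is l.c.i.\ of virtual relative dimension $0$.
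\item \textit{Alterations}. Let $Z_0$ be an integral separated scheme of finite type over $\ZZ[1/\ell]$. Then there is a projective, surjective, generically finite morphism $Z\to Z_0$ of degree prime to $\ell$ with $Z$ integral and regular.
\item \textit{Tame quotients}. Let $B$ be a regular Noetherian scheme, and let $W$ be a smooth projective $B$-scheme. Let $G$ be a finite group of order invertible on $B$ that acts on $W$ over $B$, freely on a fiberwise dense open subset. Then there is a projective birational morphism $\overline Y\to W/G$ with $\overline Y$ smooth over $B$.
\item \textit{Approximation}. Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\ZZ$.
\item \textit{Henselian pairs}. For a henselian pair $(A,I)$, the rings $A$ and $A/I$ have the same finite \'etale covers and the same \'etale cohomology with torsion coefficients.
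\end{enumerate}

For (1) see \cite[VII.1, VIII.1]{SGA6}. Result (2) is due to Gabber \cite[Theorems 2.1, 2.4]{IT}. Result (3) is the destackification theorem of Bergh and Rydh \cite{BR}, applied to the stack $[W/G]$ over $B$. Here $\overline Y$ is the coarse space of the destackification; it is projective over $W/G$ because the destackification is a sequence of blow-ups and root constructions. Result (4) is due to Popescu \cite{Pop}, and for (5) see \cite{Gab}.

\begin{definition}\label{qs}
Let $\overline Y$ be a smooth projective $U$-scheme of constant relative dimension. A quasi-section of $\overline Y$ is a $U$-morphism $Z\to\overline Y$ such that $Z\to U$ is projective and l.c.i.\ of virtual relative dimension $0$. The fiber $Z_\eta$ is then finite, and we put
\[\deg Z=\dim_K\Gamma(Z_\eta,\OO)\qquad\text{and}\qquad e(Z)=\dim Z_u.\]
\end{definition}

The plan is as follows. We first prove Theorem~\ref{galois}(1) in the ``geometric case'', where $S$ is essentially of finite type over $\ZZ$. By (3), the lifts of a torsor are parametrized by an open subscheme of a smooth projective $U$-scheme. A lift over $K$ gives a quasi-section of that scheme (Lemma~\ref{existence}), and a sequence of linkages turns the quasi-section into a finite \'etale one (Lemma~\ref{moving}). All the moving takes place in the fibers over $U$, so $U$ need not be smooth over any base. Section~\ref{reduction} disposes of finite residue fields, and Section~\ref{geometric} contains the geometric case. In Section~\ref{general} we pass to the limit and deduce the theorems of the introduction. For Theorem~\ref{main} we also need local rings to be $K(\pi,1)$; this is derived from \cite{GT} in Appendix~\ref{appendix}. The two lemmas just mentioned read as follows.

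\begin{lemma}\label{existence}
Assume that $S$ is essentially of finite type over $\ZZ[1/\ell]$. Let $\overline Y$ be as in Definition~\ref{qs}. If $\overline Y_\eta$ has a point over a finite extension of $K$ of degree prime to $\ell$, then $\overline Y$ has a quasi-section of degree prime to $\ell$.
\end{lemma}

\begin{lemma}\label{moving}
Let $\overline Y$ be as in Definition~\ref{qs}, and let $Y\subset\overline Y$ be an open subscheme such that $Y_u$ is dense in $\overline Y_u$. If $\overline Y$ has a quasi-section of degree prime to $\ell$, then there are an $\ell'$-cover $U'\to U$ and a $U$-morphism $U'\to Y$.
\end{lemma}

\section{Reduction to the case of an infinite residue field}\label{reduction}

\begin{lemma}\label{infinite}
If Lemma~\ref{moving} holds for regular local rings with infinite residue field, then it holds for all regular local rings.
\end{lemma}
\begin{proof}
Let the residue field of $S$ be finite, and fix a prime $q\ne\ell$. Put $S_0=S$ and $S_{n+1}=S_n[t]/(F_n)$, where $F_n$ is monic of degree $q$ with irreducible reduction. Each $S_n$ is local and finite \'etale of degree $q^n$ over $S$. The union $S_\infty$ is a regular local ring \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA} with infinite residue field.

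A quasi-section over $S$ pulls back to a quasi-section over $S_\infty$ of the same degree. By assumption, some $\ell'$-cover of $\spec S_\infty$ maps to $Y$. The cover and the map are defined over some $S_n$, and an $\ell'$-cover of $\spec S_n$ is an $\ell'$-cover of $U$.
\end{proof}

\section{The geometric case}\label{geometric}

The next lemma is a form of linkage \cite{PS}. The use of residual intersections to improve a cycle goes back to Chow's moving lemma and to Hironaka \cite{Hir}. We take the residual scheme on the blow-up, where it stays a local complete intersection, so the step can be repeated.

\begin{lemma}\label{link}
Assume that $k(u)$ is infinite. Let $Y\subset \overline Y$ be as in Lemma~\ref{moving}, and let $Z$ be a non-empty quasi-section of $\overline Y$. Then there is a quasi-section $Z'$ such that
\begin{enumerate}
\item $\deg Z+\deg Z'$ is divisible by $\ell$;
\item if $e(Z)>0$, then $e(Z')<e(Z)$;
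\item if $e(Z)=0$, then $Z'$ is finite \'etale over $U$ and maps to $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e=e(Z)$. Since $Z$ is projective, the map $Z\to\overline Y$ lifts to a closed embedding $Z\subset P=\overline Y\times_U\ProjSp^N_U$ with $N\geqslant1$. This embedding is regular of codimension $c$, where $c\geqslant 1$ is the relative dimension of $P$. Let $\mathcal I$ be its ideal, and let $\OO(1)$ be very ample on $P$. Choose $d$ divisible by $\ell$ such that $\mathcal I(d-1)$ is globally generated, and put $M=\Gamma(P,\mathcal I(d))$.

Let $b\colon\widetilde P\to P$ be the blow-up along $Z$. Its exceptional divisor $E=\ProjSp(\mathcal I/\mathcal I^2)$ is a $\ProjSp^{c-1}$-bundle over $Z$. The line bundle $\mathcal L=b^*\OO(d)\otimes\OO(-E)$ is generated by $M$. Moreover, $M\otimes k(u)$ embeds $(\widetilde P-E)_u=P_u-Z_u$ into a projective space, because $\mathcal I(d-1)$ is globally generated and $\OO(1)$ is very ample.

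We choose $s_1,\dots,s_c\in M$ one at a time. Let $H_i\subset\widetilde P$ be the zero scheme of $s_1,\dots,s_i$, regarded as sections of $\mathcal L$, with $H_0=\widetilde P$. We require the following.
\begin{enumerate}
\item[(i)] For $i\geqslant 1$, the section $s_i$ is a non-zero-divisor on $H_{i-1}$.
\item[(ii)] $\dim (H_i\cap E)_\eta\leqslant c-1-i$.
\item[(iii)] $\dim (H_i\cap E)_u\leqslant e+c-1-i$.
\item[(iv)] $(H_i-E)_u$ is empty or smooth over $k(u)$ of pure dimension $c-i$.
\item[(v)] The part of $(H_i-E)_u$ lying over $\overline Y-Y$ has dimension at most $c-1-i$.
\end{enumerate}
These conditions hold for $i=0$. Suppose they hold for $i-1$. To get (i), (ii), (iii) and (v) for $i$, it is enough that $s_i$ be non-zero at finitely many points of $\widetilde P$. These are the associated points of $H_{i-1}$ and the generic points of the three sets appearing in (ii), (iii), (v) for $i-1$. As $\widetilde P$ is proper over $U$, each such point specializes to a point of $\widetilde P_u$, and it is enough that $s_i$ be non-zero there. Since $M$ generates $\mathcal L$, this only asks the image of $s_i$ in $M\otimes k(u)$ to avoid finitely many proper subspaces. By Bertini's theorem, (iv) holds when this image lies in a dense open subset. The field $k(u)$ is infinite, so a suitable $s_i$ exists.

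Put $Z'=H_c$. By (i), it is regularly embedded of codimension $c$ in $\widetilde P$, and $\widetilde P\to U$ is l.c.i.\ of virtual relative dimension $c$. So $Z'\to P\to\overline Y$ is a quasi-section.

By (ii), the $s_i$ have no common zero on $E_\eta$. This means that they generate $\mathcal I/\mathcal I^2(d)$ on $Z_\eta$, and hence generate $\mathcal I(d)$ near $Z_\eta$. Their zero scheme in $P_\eta$, as sections of $\OO(d)$, is therefore $Z_\eta\sqcup Z'_\eta$. B\'ezout's theorem gives
\[\deg Z+\deg Z'=d^c\deg P_\eta,\]
which proves (1). By (iii) and (iv), $\dim Z'_u\leqslant\max(e-1,0)$, which proves (2).

Let $e=0$. The proper $U$-scheme $Z'\cap E$ has empty closed fiber by (iii), so it is empty. Thus $Z'$ is cut out by $c$ equations in the smooth $U$-scheme $P-Z$. By (iv) and (v), it is \'etale over $U$ and maps to $Y$ in a neighborhood of $Z'_u$. Since $Z'$ is proper over $U$, this neighborhood is all of $Z'$, and $Z'$ is finite over $U$.
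\end{proof}

\begin{proof}[Proof of Lemma~\ref{moving}]
By Lemma~\ref{infinite}, we may assume that $k(u)$ is infinite. Lemma~\ref{link} changes only the sign of the degree modulo $\ell$. So it takes a quasi-section $Z$ of degree prime to $\ell$ to another one, which in particular is non-empty. After at most $e(Z)+1$ steps we reach a finite \'etale $U$-scheme of degree prime to $\ell$ that maps to $Y$. One of its components is the required cover.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{existence}]
There is a closed point of $\overline Y_\eta$ of degree prime to $\ell$. Let $Z_0\subset\overline Y$ be its closure with the reduced structure. Spread $U$ and $Z_0$ out to schemes of finite type over $\ZZ[1/\ell]$, apply Gabber's theorem, and restrict to $U$. We get an integral regular scheme $Z\to Z_0$ that is projective and generically finite over $U$, of degree prime to $\ell$. A closed embedding $Z\subset\ProjSp^N_U$ is regular, as both schemes are regular. Its codimension is constant, and it equals $N$ at the generic point of $Z$. So $Z$ is a quasi-section.
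\end{proof}

Together the two lemmas give the following statement.

\begin{theorem}\label{index}
Let $S$ be essentially of finite type over $\ZZ[1/\ell]$, and let $Y\subset\overline Y$ be as in Lemma~\ref{moving}. If $\overline Y_\eta$ has a point over an extension of $K$ of degree prime to $\ell$, then $Y$ has a point over an $\ell'$-cover of $U$.
\end{theorem}

We now describe lifts of a torsor by points of such a scheme. Over a field, the use of twisted quotients of a linear representation for this purpose is classical, cf.\ \cite{CT}.

\begin{lemma}\label{model}
Let $B$ be a connected regular Noetherian scheme on which $\ell$ is invertible. Let $\widetilde Q\to Q$ be a surjection of finite $\ell$-groups, and let $T\to B$ be a $Q$-torsor. Then there are a smooth projective $B$-scheme $\overline Y$ of constant relative dimension and a fiberwise dense open subscheme $Y\subset\overline Y$ such that
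\begin{enumerate}
\item the torsor $T\times_BY$ lifts to a $\widetilde Q$-torsor over $Y$;
\item if $T$ lifts to a $\widetilde Q$-torsor over an infinite field $L$ containing the function field of $B$, then $\overline Y(L)\ne\varnothing$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=|\widetilde Q|$. Let $\widetilde Q$ act on $\AffSp^n\subset\ProjSp^n$ through the regular representation, and diagonally on $W=T\times_B\ProjSp^n_B$. The action is free on the open subset $W^\circ$ where the point of $\ProjSp^n$ lies in $\AffSp^n$ and has pairwise distinct coordinates. Let $\overline Y\to W/\widetilde Q$ be given by result (3) of Section~\ref{preliminaries}, and let $Y$ be the preimage of $W^\circ/\widetilde Q$.

Since $\widetilde Q\to Q$ is surjective, the generic fiber of $W/\widetilde Q$ is geometrically irreducible, and so is that of $\overline Y$. As $\overline Y$ is smooth and proper over $B$, all its fibers are irreducible. The map $\overline Y\to W/\widetilde Q$ is surjective, so $Y$ meets every fiber and is fiberwise dense.

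The $\widetilde Q$-torsor $W^\circ\to W^\circ/\widetilde Q$ maps equivariantly to $T$. Its pullback to $Y$ proves (1).

For (2), let $\widetilde T$ be a $\widetilde Q$-torsor over $L$ with an equivariant map to $T_L$. It induces a dominant morphism
\[(\widetilde T\times_L\AffSp^n_L)/\widetilde Q\longrightarrow (W/\widetilde Q)_L.\]
By Hilbert's Theorem 90, the source is an affine space over $L$. So the $L$-points are dense in $(W/\widetilde Q)_L$. One of them lies in the open subset over which $\overline Y\to W/\widetilde Q$ is an isomorphism.
\end{proof}

\begin{theorem}\label{geometricCase}
Theorem~\ref{galois}(1) holds if $S$ is essentially of finite type over $\ZZ[1/\ell]$.
\end{theorem}
\begin{proof}
If $K$ is finite, then $S=K$ and there is nothing to prove. So let $K$ be infinite. The torsor and its lift are given by homomorphisms $\varphi\colon\pi_1(U)\to\Gamma$ and $\psi\colon\Gal(K)\to\widetilde\Gamma$, where $\psi$ lifts $\varphi\circ\rho$. Replacing $\Gamma$ and $\widetilde\Gamma$ by the images, we may assume that $\varphi$ and $\psi$ are surjective.

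Let $\widetilde Q$ be a Sylow $\ell$-subgroup of $\widetilde\Gamma$. Its image $Q$ is a Sylow $\ell$-subgroup of $\Gamma$. Let $T\to U$ be the given $\Gamma$-torsor, and put $B=T/Q$. Then $B$ is an $\ell'$-cover of $U$, and $T\to B$ is a $Q$-torsor that induces the pullback of the given torsor to $B$. Let $L$ be the fixed field of $\psi^{-1}(\widetilde Q)$. It has degree prime to $\ell$ over $K$ and contains the function field of $B$. The restriction of $\psi$ lifts $T\to B$ to a $\widetilde Q$-torsor over $L$.

Take $Y\subset \overline Y$ from Lemma~\ref{model} and regard them as $U$-schemes. Since $B\to U$ is finite \'etale, they satisfy the assumptions of Theorem~\ref{index}, and $\overline Y(L)\neq\varnothing$. So there is an $\ell'$-cover $U'$ of $U$ with a $U$-morphism $U'\to Y\to B$. By Lemma~\ref{model}(1), $T\times_BU'$ lifts to a $\widetilde Q$-torsor. The induced $\widetilde\Gamma$-torsor over $U'$ is the required lift.
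\end{proof}

\section{The general case}\label{general}

\begin{lemma}\label{limit}
Let $R$ be a local ring that is a filtered colimit of regular local rings $S^\alpha$ essentially of finite type over $\ZZ$. Assume that $\ell$ is invertible in $R$. Then both parts of Theorem~\ref{galois} hold with $R$ in place of $S$.
\end{lemma}
\begin{proof}
The ring $R$ is a normal domain. Let $G$ be the absolute Galois group of its fraction field, and let $\Pi=\pi_1(\spec R)$. By normality, $\rho\colon G\to\Pi$ is surjective.

(1) A lift of a torsor over the fraction field is defined over $R[1/f]$ for some $f\ne0$. For large $\alpha$, the prime $\ell$ is invertible in $S^\alpha$, the element $f$ comes from some $f_\alpha\in S^\alpha$, the torsor is defined over $S^\alpha$, and its lift is defined over $S^\alpha[1/f_\alpha]$. As $f_\alpha\ne0$, Theorem~\ref{geometricCase} gives a lift over an $\ell'$-cover of $\spec S^\alpha$. We pull this cover back to $R$ and take a component of degree prime to $\ell$.

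(2) Let $H\subset\Pi$ be a topologically finitely generated closed pro-$\ell$ subgroup. For an open normal subgroup $N\subset G$, let $\Sigma_N$ be the set of continuous homomorphisms $H\to G/N$ that lift the projection $H\to\Pi/\rho(N)$. This set is finite, since $H$ is finitely generated.

By (1), applied to the surjection $G/N\to\Pi/\rho(N)$, the projection $\Pi\to\Pi/\rho(N)$ lifts to $G/N$ on an open subgroup $\Pi'$ of index prime to $\ell$. It then lifts on every conjugate of $\Pi'$. The pro-$\ell$ group $H$ has a fixed point on $\Pi/\Pi'$, so it lies in such a conjugate. Hence $\Sigma_N\ne\varnothing$.

An element of the non-empty set $\varprojlim\Sigma_N$ is a continuous homomorphism $s\colon H\to G$. Since the subgroups $\rho(N)$ have trivial intersection, $\rho\circ s$ is the inclusion of $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{galois}]
By Popescu's theorem, Lemma~\ref{limit} applies to $S$.
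\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be a $\pi$-finite space whose groups $\pi_i$, $i\geqslant2$, have orders invertible in $S$. Denote by $X(U)$ the space of sections of the associated constant sheaf on $U_{\et}$. Then the canonical map
\[\varinjlim\nolimits_{\Gamma}\Map(B\Gamma,X)\longrightarrow X(U)\tag{$*$}\]
is an equivalence, where $\Gamma$ runs over the finite quotients of $\pi_1(U)$. For $1$-truncated $X$ this is Galois theory. The general case follows by induction on the Postnikov tower, because the cohomology of $\pi_1(U)$ and of $U_{\et}$ agree for the local systems that occur (Theorem~\ref{kpi1}); cf.\ \cite[\S4]{AM}. The same holds for $\eta$ and $\Gal(K)$.

Let $F$ be a stalk of $\mathcal F$. The sheaf $\mathcal F$ is classified by a point of $B\Aut(F)(U)$. By obstruction theory, $B\Aut(F)$ is $\pi$-finite and its groups $\pi_i$, $i\geqslant 2$, have orders invertible in $S$. By $(*)$, there are a finite quotient $\Gamma$ of $\pi_1(U)$ and a fibration $X\to B\Gamma$ with fiber $F$ from which $\mathcal F$ is pulled back. Thus a section of $\mathcal F$ is a lift to $X$ of the $\Gamma$-torsor $T\in B\Gamma(U)$.

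Apply $(*)$ over $\eta$ to $X$ and to $B\Gamma$. It shows that a section of $\mathcal F$ over $\eta$ comes from a map $B\widetilde\Gamma\to X$ over $B\Gamma$, where $\widetilde\Gamma$ is a finite quotient of $\Gal(K)$ that dominates $\Gamma$. In particular, $T$ lifts to a $\widetilde\Gamma$-torsor over $K$. By Theorem~\ref{galois}, it lifts to a point of $B\widetilde\Gamma(U')$ for an $\ell'$-cover $U'$. The image of this point in $X(U')$ is a section of $\mathcal F$ over $U'$. This proves (1).

For (2), apply (1) to the sheaf of paths between the two sections. This sheaf is again locally constant and $\pi$-finite, and it satisfies the same condition on orders.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{abelian}]
A class $a\in\HH^n_{\et}(U,\Lambda)$ is a section of $K(\Lambda,n)$ up to homotopy. Suppose that $a|_\eta=0$. For each prime $\ell$ dividing the order of $\Lambda$, the class $a$ vanishes on an $\ell'$-cover by Theorem~\ref{main}(2). Taking the trace, we see that $a$ is killed by an integer prime to $\ell$. Hence $a=0$.
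\end{proof}

To pass to singular rings we use Hoobler's trick \cite{Hoo}.

\begin{lemma}\label{hoobler}
Every local ring $A$ is a quotient $R/I$, where $(R,I)$ is a henselian pair and $R$ is a local ring that is a filtered colimit of local rings of smooth $\ZZ$-schemes.
\end{lemma}
\begin{proof}
Write $A$ as a quotient of a polynomial ring over $\ZZ$, possibly in infinitely many variables. Localize at the preimage of the maximal ideal, and henselize along the kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
By Lemma~\ref{hoobler} and result (5) of Section~\ref{preliminaries}, we may replace $A$ by $R$. Its fraction field $L$ has characteristic zero, and Lemma~\ref{limit} applies to $R$.

(1) The subgroup embeds into $\Gal(L)$ as a closed subgroup. So it is the absolute Galois group of an algebraic extension of $L$.

(2) Let $\Pi=\pi_1(\spec R)$. The map $\HH^n(\Pi,\ZZ/\ell)\to\HH^n_{\et}(R,\ZZ/\ell)$ is bijective for $n=1$ and injective for $n=2$, so we may compute in $\Pi$. By Dwyer \cite{Dwy}, $\langle a,b,c\rangle$ contains zero if and only if $(a,b,c)\colon\Pi\to(\ZZ/\ell)^3$ lifts to the group of upper unitriangular $4\times4$ matrices over $\ZZ/\ell$. Over a field, every defined triple Massey product of degree one classes contains zero \cite{EM, MT}. So there is a lift over $L$, and by Lemma~\ref{limit} there is a lift over an open subgroup $\Pi'\subset \Pi$ of index $m$ prime to $\ell$.

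The set $\langle a,b,c\rangle$ is a coset $w+a\cup\HH^1(\Pi)+\HH^1(\Pi)\cup c$. We have shown that $w|_{\Pi'}$ lies in $a\cup\HH^1(\Pi')+\HH^1(\Pi')\cup c$. By corestriction and the projection formula, $mw$ lies in $a\cup\HH^1(\Pi)+\HH^1(\Pi)\cup c$. So does $w$, and the coset contains zero.
\end{proof}

\appendix

\section{Local rings and the \texorpdfstring{$K(\pi,1)$}{K(pi,1)} property}\label{appendix}

Here we prove the comparison used for Theorem~\ref{main}. It is not needed for Theorems~\ref{galois} and~\ref{transfer}. For rings containing a field it is known by work of Kerz \cite{Ker} and Achinger \cite{Ach}. Step 3 below follows Kerz's reduction to affine space, and Step 4 is the usual trace argument on a relative curve.

\begin{theorem}\label{kpi1}
Let $A$ be a local ring, and let $\Lambda$ be a locally constant sheaf of finite abelian groups on $(\spec A)_{\et}$ of order invertible in $A$. Then $\HH^*(\pi_1(\spec A),\Lambda)\to\HH^*_{\et}(A,\Lambda)$ is an isomorphism.
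\end{theorem}

Let $V$ be the spectrum of a discrete valuation ring in which $\ell$ is invertible and whose residue field is algebraically closed. Call a ring \emph{standard} if it is the semi-local ring of an irreducible smooth affine $V$-scheme at a finite set of closed points of the closed fiber. Write $\HH^n(-)=\HH^n_{\et}(-,\mu_\ell^{\otimes n})$. We use two results on a standard ring $R$ with fraction field $L$.

\begin{enumerate}
\item[(a)] The map $\HH^n(R)\to\HH^n(L)$ is injective, and its image consists of the classes with zero residue at all primes of height one. The injectivity also holds for the localization of $R$ at the generic points of the closed fiber. See \cite[\S2, Lemmas 2.1, 2.2]{GT}.
\item[(b)] Let $f$ lie in the Jacobson radical of $R$ and vanish on no component of the closed fiber. Then there are a semi-local ring $R_0$ of some $\AffSp^m_V$ at closed points of the closed fiber, a faithfully flat essentially \'etale map $R_0\to R$, and $h\in R_0$ such that $\sqrt{hR}=\sqrt{fR}$ and $R_0/hR_0=R/hR$. This is the Lindel--Ojanguren--Gabber lemma of Panin and Stavrova, in the semi-local form \cite[Theorem A.1]{GT}.
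\end{enumerate}

\begin{lemma}\label{symbols}
Let $O$ be a semi-local principal ideal domain with infinite residue fields in which $\ell$ is invertible, and let $L$ be its fraction field. A class in $\HH^n(L)$, $n\geqslant1$, with zero residue at all maximal ideals of $O$ is a sum of symbols of units of $O$.
\end{lemma}
\begin{proof}
By the norm residue theorem \cite{Voe}, we may work in Milnor $K$-theory modulo $\ell$. Let $\pi_i$ be generators of the maximal ideals, and let $k_i$ be the residue fields. For $i\ne j$ choose a unit $c$ such that $w=\pi_i+c\pi_j$ is a unit. The relations $\{\pi_i/w,c\pi_j/w\}=0$ and $\{\pi_i,\pi_i\}=\{\pi_i,-1\}$ show that every class has the form $\beta+\sum\{\pi_i\}\beta_i$, where $\beta$ and the $\beta_i$ are sums of symbols of units. Its residue at $\pi_i$ is the reduction of $\beta_i$.

It remains to see that, modulo symbols of units, $\{\pi_i\}\beta_i$ depends only on the image of $\beta_i$ in $K^M_{n-1}(k_i)/\ell$. Steinberg relations lift from $k_i$ to $O$ by the Chinese remainder theorem. A unit congruent to $1$ modulo $\pi_i$ is a product of two units of the form $1-\pi_iv$ with $v\in O^\times$, since the residue fields are infinite. Finally, $\{\pi_i,1-\pi_iv\}=-\{v,1-\pi_iv\}$.
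\end{proof}

\begin{proof}[Proof of Theorem~\ref{kpi1}]
Call a class \emph{negligible} if it vanishes on some finite \'etale cover. Symbols of units of positive degree are negligible. Sums, pullbacks, and traces along finite \'etale maps of negligible classes are negligible. By d\'evissage and the Hochschild--Serre spectral sequence, it is enough to prove the following. If $\ell$ is invertible in $A$ and $A'$ is a finite \'etale $A$-algebra, then every $a\in\HH^n(A')$, $n\geqslant1$, is negligible.

\textit{Step 1}. By Lemma~\ref{hoobler}, result (5) of Section~\ref{preliminaries}, and a limit argument, we may assume that $A$ is a local ring of a smooth affine $\ZZ[1/\ell]$-scheme. Spreading out $A'$ and $a$ and specializing the point, we may assume that it is the local ring at a closed point. Let $p$ be its characteristic. Let $V$ be the spectrum of the union of a tower of local finite \'etale extensions of $\ZZ_{(p)}$, chosen so that the residue field is $\overline{\mathbb F}_p$. The base change of $A'$ to $V$ is a union of finite \'etale $A'$-algebras and a finite product of standard rings. So it suffices to treat $a\in\HH^n(R)$ for a standard ring $R$.

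\textit{Step 2}. Let $O$ be the localization of $R$ at the generic points of the closed fiber. By Lemma~\ref{symbols}, over the fraction field we have
\[a=\sum\nolimits_j\{f_{j1},\dots,f_{jn}\},\qquad f_{ji}\in R\cap O^\times.\]
If $R$ has relative dimension $0$, then $R=O$, and $a$ is negligible by (a). Otherwise, choose $f\in R\cap O^\times$ in the Jacobson radical of $R$ and divisible by all the $f_{ji}$.

\textit{Step 3}. Take $R_0$ and $h$ from (b). Choose $N$ such that every $f_{ji}$ divides $h^N$. Since $R_0/h^{N+1}R_0=R/h^{N+1}R$, there are $g_{ji}\in R_0$ with $g_{ji}=u_{ji}f_{ji}$ and $u_{ji}\in1+hR$. By faithful flatness, the $g_{ji}$ are units of $R_0[1/h]$.

The class $\sum_j\{g_{j1},\dots,g_{jn}\}$ therefore has zero residue at the height one primes of $R_0$ that do not contain $h$. At a height one prime containing $h$, the rings $R_0$ and $R$ have the same henselization, and the $u_{ji}$ are $\ell$-th powers in it. There the class has the same residue as $a$, namely zero. By (a), it comes from some $a_0\in\HH^n(R_0)$.

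After we adjoin $\ell$-th roots of the units $u_{ji}$ to $R$, the classes $a$ and $a_0$ agree generically. By (a), they agree. So it suffices to show that $a_0$ is negligible.

\textit{Step 4}. The class $a_0$ is defined on an open subset $W=\{F\ne0\}\subset\AffSp^m_V$, where the polynomial $F$ is a unit of $R_0$. By Lemma~\ref{symbols} and (a), it is a sum of symbols of units on some open subset $W_0\subset W$ that meets the closed fiber. Choose $w\in W_0(V)$. Let $\xi\in W(R_0)$ be the tautological point, and put
\[\lambda(s)=\xi+s^{-1}(w-\xi),\qquad P(s)=s^rF(\lambda(s))/F(\xi),\qquad r=\deg F+2.\]
Then $P\in R_0[s]$ is monic of degree $r$ and $P(0)=0$. So $\lambda$ is a morphism from $C=\ProjSp^1_{R_0}-\{P=0\}$ to $W$, with $\lambda(\infty)=\xi$ and $\lambda(1)=w$. In particular, $\lambda^{-1}(W_0)$ is dense in each closed fiber of $C$.

Choose a monic $Q\in R_0[s]$ of degree $r-1$ whose roots on each closed fiber are distinct and lie in $\lambda^{-1}(W_0)$. Then $\phi=Q/P\colon C\to\AffSp^1_{R_0}$ is finite and flat, and $\phi^{-1}(0)=\{\infty\}\sqcup D_0$, where $D_0=\{Q=0\}$ is finite \'etale over $R_0$ and maps to $W_0$. In particular, $\phi$ is generically \'etale on each closed fiber. Hence, for a suitable $c\in R_0$, the scheme $D_1=\phi^{-1}(c)$ is also finite \'etale over $R_0$ and maps to $W_0$.

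The class $\tr_\phi(\lambda^*a_0)$ lies in $\HH^n(\AffSp^1_{R_0})=\HH^n(R_0)$, so its values at $0$ and at $c$ agree. The trace commutes with base change \cite[XVII, 6.2.3]{SGA4}, and we get
\[a_0=\tr_{D_1/R_0}(\lambda^*a_0)-\tr_{D_0/R_0}(\lambda^*a_0).\]
Both terms on the right are negligible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ach} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. \textbf{210} (2017).

\bibitem{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA~4), tome 3, Lecture Notes in Math. 305.

\bibitem{AM} M.~Artin, B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100.

\bibitem{BR} D.~Bergh, D.~Rydh, \emph{Functorial destackification and weak factorization of orbifolds}, arXiv:1905.00872.

\bibitem{SGA6} P.~Berthelot, A.~Grothendieck, L.~Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch} (SGA~6), Lecture Notes in Math. 225.

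\bibitem{BO} S.~Bloch, A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Rational connectedness and Galois covers of the projective line}, Ann. of Math. \textbf{151} (2000).

\bibitem{CTHK} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler, B.~Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. \textbf{16} (1997).

\bibitem{Dwy} W.~Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra \textbf{6} (1975).

\bibitem{EM} I.~Efrat, E.~Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem{Feld} N.~Feld, \emph{Finite-coefficient Gersten injectivity fails in ramified mixed characteristic}, arXiv:2608.05005.

\bibitem{Gab} O.~Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. \textbf{87} (1994).

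\bibitem{GT} I.~Gaidai-Turlov, \emph{The Bloch--Ogus theorem over DVR}, arXiv:2506.06892.

\bibitem{Gei} T.~Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. \textbf{248} (2004).

\bibitem{EGA} A.~Grothendieck, J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{Hir} H.~Hironaka, \emph{Smoothing of algebraic cycles of small dimensions}, Amer. J. Math. \textbf{90} (1968).

\bibitem{Hoo} R.~Hoobler, \emph{The Merkuriev--Suslin theorem for any semi-local ring}, J. Pure Appl. Algebra \textbf{207} (2006).

\bibitem{IT} L.~Illusie, M.~Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{Ker} M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. \textbf{175} (2009).

\bibitem{Liu} F.~Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

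\bibitem{Lud} M.~L\"uders, \emph{Bloch--Ogus theory for smooth and semi-stable schemes in mixed characteristic}, arXiv:2201.11553.

\bibitem{MT} J.~Min\'a\v{c}, N.~D.~T\^an, \emph{Triple Massey products vanish over all fields}, J. London Math. Soc. \textbf{94} (2016).

\bibitem{OAI} OpenAI, \emph{An integral counterexample to Gersten's conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{Pan} I.~Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Proc. Steklov Inst. Math. \textbf{241} (2003).

\bibitem{PGT} I.~Panin, I.~Gaidai-Turlov, \emph{Unramified case of Colliot-Th\'el\`ene conjecture on quadratic forms}, arXiv:2611.10978.

\bibitem{PS} C.~Peskine, L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. \textbf{26} (1974).

\bibitem{Pop} D.~Popescu, \emph{On a question of Swan}, with an appendix by K.~\v{C}esnavi\v{c}ius, Algebr. Geom. \textbf{6} (2019).

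\bibitem{Sak} M.~Sakagaito, \emph{A note on Gersten's conjecture for \'etale cohomology over two-dimensional henselian regular local rings}, arXiv:1903.01677.

\bibitem{SS} J.~Schmidt, F.~Strunk, \emph{A Bloch--Ogus theorem for henselian local rings in mixed characteristic}, arXiv:1904.02937.

\bibitem{Tur} A.~Tursunbaev, \emph{The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms}, arXiv:2612.04284.

\bibitem{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. \textbf{174} (2011).

\end{thebibliography}

\end{document}
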